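\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\PP{\mathbb P}
\def\TT{\mathbb T}
\def\OO{{\cal O}}
\def\cA{{\cal A}}
\def\cD{{\cal D}}
\def\oo{\mathfrak o}
\def\mm{\mathfrak m}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}

\title{Resolution of Arithmetic Schemes\\ in Large Residue Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove resolution of singularities in mixed characteristic, in every dimension, when the residue characteristics exceed a bound that depends only on the dimension. In particular, a smooth projective variety over a $p$-adic field has a regular projective model whose special fibre is supported on a strict normal crossings divisor, as soon as $p$ is large compared with its dimension. No base change is made, and nothing is assumed about degrees or ramification.

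The centers are selected by a convex price on weighted blowups. Frobenius roots and invariant theory provide a descent in dimension which shows that the cheapest center is unique and that blowing it up raises the price. This argument takes place in characteristic $p$. It is then transcribed to mixed characteristic by dividing out one power of the uniformizer at a time.
\end{abstract}

\section*{Introduction}

{\small\it
This time the board is defined over the $p$-adic integers, and Mephisto has been handed the Frobenius. Dido asks for one concession: she may learn the dimension first and exclude some primes afterwards. She also stops looking for the points of largest order. Every center now carries a price, and she buys the cheapest.}\\

Hauser and Schicho \cite{HS} isolated the logic of Hironaka's proof \cite{Hi} as a game. They observed that the obstacle to playing it outside characteristic zero is the descent in dimension. We give a substitute for this descent when the characteristic is large compared with the dimension, and we use it to resolve arithmetic schemes.

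\begin{thm}\label{main}
For every $d$ there is a number $p(d)$ with the following property. Let $\oo$ be a Dedekind domain of characteristic zero whose residue fields are perfect of characteristic $>p(d)$. Let $X$ be an integral scheme, flat and projective over $\oo$, of relative dimension $d$. Then there is a projective birational morphism $Y\to X$ such that
\begin{enumerate}
\item $Y$ is regular;
\item every closed fibre of $Y$ is supported on a strict normal crossings divisor;
\item $Y\to X$ is an isomorphism over the smooth locus of the generic fibre.
\end{enumerate}
\end{thm}

By Chow's lemma, every integral separated flat $\oo$-scheme of finite type and relative dimension $d$ then has a resolution. The theorem applies to $\oo=\Z[1/p(d)!]$, and to the ring of integers of every finite extension of $\Q_p$ with $p>p(d)$.

Two examples explain the method. In characteristic $p$, the surface $z^p+y^px=0$ has the same singularity at all closed points of the $x$-axis. The lexicographic invariant of weighted resolution nevertheless asks for the origin as center, and the singularity reappears. One would rather drop $x$ from the center, even though this increases the weight of $y$ a little. So we minimize a sum $\sum c_iw_i$ over the weights $w_1\ge w_2\ge\dots$ of the admissible centers, with all $c_i$ much larger than $1/p$. On the other hand, the vertex of a quadric cone must come out cheaper than its smooth points. This forces the $c_i$ to decrease quickly. For large $p$ there is room for both demands.

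The first section introduces the price. The second contains the descent in dimension: a valuation that is close to being monomial is dominated by a cheaper one that is monomial. The third deduces that cheapest centers are unique and fit together. The fourth passes to mixed characteristic, and the last proves Theorem~\ref{main}.

\section*{Comparison with existing results}

In mixed characteristic, resolution is known for schemes of dimension two by Lipman \cite{Li} and of dimension three by Cossart and Piltant \cite{CP}. In higher dimension one has de Jong's alterations \cite{dJ}, which enlarge the function field. To our knowledge, Theorem~\ref{main} is new for every $d\ge3$.

For varieties over a field, Bierstone, Grigoriev, Milman and W\l odarczyk \cite{BGMW} obtain resolution when the characteristic is large compared with the degrees of the equations. The closest result to ours is due to Perry and Schreieder \cite{PS}. They sketch a proof of resolution over perfect fields of characteristic large compared with the dimension. They also report an anonymous formal proof in arbitrary positive characteristic, which we have not examined. Other approaches are announced in \cite{Hu,Ti}. None of these is used here. The failure of the classical invariants in characteristic $p$ is exhibited in \cite{HP}.

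Several ingredients are borrowed. Resolution by weighted blowups is due to Abramovich, Temkin and W\l odarczyk \cite{ATW} and to McQuillan \cite{McQ}, and a version with boundary is in \cite{ABQTW}. We present these blowups by torus actions, following W\l odarczyk \cite{Wl}. Choosing a center by convex optimization goes back to Kempf \cite{Ke}. Lemma~\ref{roots} uses the Frobenius roots of the theory of test ideals \cite{BMS}. Lemma~\ref{low} is the low height theorem of \cite{IMP}. Lemma~\ref{inv} is a form of non-archimedean Kempf--Ness theory \cite{Bu}, and Lemma~\ref{lift} is modelled on Kiselman's minimum principle \cite{Ki}. Lemma~\ref{destack} is a simple case of destackification \cite{Be}.

Let us also say what is not proved. Small primes remain open, and the bound our proof gives is doubly exponential in $d$. The morphism $Y\to X$ may modify regular points of the closed fibres. Finally, our blowups are weighted, so we do not realize the game of \cite{HS} itself in characteristic $p$.

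%-------------------------------------------------
\section{Tariff}

In the first three sections, $k$ is an algebraically closed field of characteristic $p$. We fix $N\ge2$. Our local rings have dimension at most $N$, not counting an auxiliary variable $\sigma$. The letter $C$ stands for positive constants that depend only on $N$.

\paragraph{Constants.} Four further constants $\Gamma,C_0,C_1,C_2$ are chosen sufficiently large, in this order. Take real numbers $1=c_1>c_2>\dots>c_{2N}$, linearly independent over $\Q$, with
\[ c_i^2/2C_1\le c_{i+1}\le c_i^2/C_1 .\]
Take rational numbers $\varepsilon_i\in[c_i/2C_0,\,c_i/C_0]$ and an integer $K\ge C_2/c_N$. We assume from now on that
\[ p>NK .\]

\paragraph{Centers.} Let $R$ be a regular local ring with maximal ideal $\mm$. A {\em boundary} is a part $t=(t_1,\dots,t_s)$ of a regular system of parameters, considered up to units. {\em Coordinates} are elements $x=(x_1,\dots,x_n)$ that complete $t$ to such a system.

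\begin{defn}
Give rational weights $w_i\ge0$ to coordinates $x_i$ and $w'_j\ge0$ to the $t_j$. The {\em center} defined by these data is the filtration $F$ in which $F^a$ is generated by the monomials in $(x,t)$ of weight at least $a$. Its {\em support} is $V(F^{>0})$. If $w$ and $w'$ are sorted decreasingly, its {\em price} is
\[ c(F)=\sum_i c_iw_i+\sum_j c_{N+j}w'_j .\]
The center is {\em admissible} for an ideal $I$ if $I\subseteq F^1$. The {\em initial ideal} of $I$ is then the ideal of $\gr_FR$ generated by the image of $I$ in $F^1/F^{>1}$. We write $\gamma(I)$ for the infimum of the prices of admissible centers, with $\gamma(R)=\infty$. A center attaining it is {\em optimal}.
\end{defn}

The ring $\gr_FR$ is a polynomial ring over $R/F^{>0}$ in the variables of positive weight. The price is a convex increasing function of the weights, and it determines the sorted weights. Weights larger than $1$ can be lowered to $1$ without losing admissibility, so optimal centers have weights at most $1$.

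\begin{lem}\label{recog}
{\rm(a)} If $F$ has weights $w$ and $y$ are coordinates with $y_i\in F^{w_i}$, then $y$ defines $F$.

{\rm(b)} Let $R,R^\flat$ be regular local rings of the same dimension, with boundaries $t,t^\flat$. Let $R/I\cong R^\flat/I^\flat$ be an isomorphism of local rings taking $t$ to $t^\flat$. Then the admissible centers with weights at most $1$ for $I$ and for $I^\flat$ correspond bijectively. The correspondence preserves the weights, the images in the quotient ring, and the initial ideals.
\end{lem}

\begin{proof}
The length of $R/(F^a+\mm^j)$ is a number of monomials, and depends only on the weights. This gives (a), since the center defined by $y$ is contained in $F$.

For (b), let $y^\flat$ define an admissible center $F^\flat$. Its images in the quotient lift to coordinates $y$ of $R$, because the dimensions agree. Let $F$ be the center they define with the same weights. Then $R/(I+F^1+\mm^j)\cong R^\flat/(F^{\flat1}+\mm^{\flat j})$ has the same length as $R/(F^1+\mm^j)$. Hence $I\subseteq F^1$. The ideals $F^a$ with $a\le1$ contain $I$ and determine $F$, so we get a bijection. The initial ideal is generated by the kernel in degree $1$ of $\gr_FR\to\gr_F(R/I)$. This map depends only on $R/I$ and the images of $(y,t)$.
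\end{proof}

\begin{lem}[Adaptation]\label{adapt}
Let $F$ be a center for the boundary $t$, and let $(t,t_0)$ be a larger boundary. Either $t_0$ can be used as a coordinate of weight $0$ for $F$, or $F$ is contained in a strictly cheaper center for the boundary $(t,t_0)$.
\end{lem}

\begin{proof}
Sort the weights. Let $x_j$ be the last coordinate occurring in the linear part of $t_0$, and put $a=w_j$. If $a=0$ we are in the first case. Otherwise replace $x_j$ by $t_0$, with weight $a$. Raise the boundary weights to at least $a$ and the remaining weights to at least $a/2$. The new center contains $F$, since $x_j\in(t_0,t,x_1,\dots,x_{j-1})+\mm^2$. Let $l$ be the last index with $w_l\ge a/2$. The price of the coordinates drops by at least $c_la-\frac a2\sum_{i\ge l}c_i\ge c_la/4$. The price of the boundary rises by at most $2c_{N+1}a$.
\end{proof}

\begin{lem}\label{exist}
Every proper ideal $I$ of $k[[x,t]]$ has an optimal center. If $I$ and $t$ come from a smooth variety, some optimal center is defined on an \'etale neighborhood. There is no infinite strictly increasing sequence of numbers $\gamma(I)$.
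\end{lem}

\begin{proof}
For a monomial ideal $\mathfrak c$, the admissible weights in the given coordinates form a rational polyhedron. The price attains its minimum $c(\mathfrak c)$ there at a rational point.

Take admissible centers whose prices tend to $\gamma(I)$ and whose weights converge. Let $\mathfrak c$ be generated by the monomials of limit weight at least $1$. For every $j$ there are coordinates $y$ with $I\subseteq\mathfrak c(y,t)+\mm^j$. The condition $I\subseteq\mathfrak c(y,t)$ is a finite system of polynomial equations in $y$ and auxiliary unknowns. Over a complete local ring, such a system is solvable if it is solvable modulo all $\mm^j$ \cite{PP}. Hence $\gamma(I)=c(\mathfrak c)$ is attained. Artin approximation \cite{Ar} gives the second assertion.

Any infinite sequence of monomial ideals has an earlier member containing a later one \cite{Ma}. Since $c(\mathfrak c)$ increases with $\mathfrak c$, the third assertion follows.
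\end{proof}

%-------------------------------------------------
\section{Haggling}

Valuations of a power series ring $R$ over $k$ are nonnegative and trivial on $k$. They take values in a discrete subgroup of $\Q$, or the value $\infty$. We say that $v'$ {\em dominates} $v$ if $v'(f)\ge v(f)$ for all $f\in R$. A center is the same thing as a {\em monomial} valuation.

\subsection{Roots.}

Let $x$ be a full system of parameters of $R$, and let $q$ be a power of $p$. Write $f=\sum x^\alpha f_\alpha^q$ with $0\le\alpha_i<q$, and put $\Tr_qf=f_{(q-1,\dots,q-1)}$. This is the iterated Cartier operator applied to $f\,dx_1\wedge\dots\wedge dx_n$.

\begin{defn}
A valuation $v$ has {\em discrepancy at most $\cD$} if
\[ q\,v(\Tr_qf)\ge v(f)-(q-1)\cD\qquad\text{for all $f$ and $q$.}\]
\end{defn}

The Cartier operator is intrinsic. So the condition does not change if $x$ is replaced by another $p$-basis whose Jacobian determinant has value $0$. A monomial valuation satisfies it with $\cD$ the sum of its weights. If $\delta=\cD-\sum v(x_i)$, then applying the condition to monomial multiples of $f$ gives
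\begin{equation}\label{comp}
v(x^\alpha f_\alpha^q)\ge v(f)-q\delta\qquad\text{for all }\alpha .
\end{equation}

The next lemma reduces domination to functions of bounded value.

\begin{lem}\label{roots}
Let $x=(z,b)$, where $b$ may be empty, let $v$ and $\delta$ be as above, and let $T>2\delta$. Let $v^0$ be a valuation of $k[[z]]$ such that $v^0(z_i)\ge v(z_i)$ and
\[ v^0(g(z,0))\ge\min(v(g),T)\qquad\text{for all }g\in R .\]
Let $v^1$ be the Gauss extension of $v^0$ with $v^1(b_j)=v(b_j)+2\delta$. Then $v^1\ge(1-2\delta/T)\,v$.
\end{lem}

\begin{proof}
Let $f=\sum f^{(\beta)}(z)b^\beta$ and $0<a\le v(f)$. Let $\beta$ be the lexicographically first exponent whose term has value $v^1(f)$. Passing to a power of $f$ multiplies $a$, $\beta$ and $v^1(f)$ by the same factor. So we may assume that
\[ q/2\le\max(|\beta|,a/T)<q \]
for some power $q$ of $p$. Then $f^{(\beta)}=\sum_\alpha z^\alpha f_{(\alpha,\beta)}(z,0)^q$. By (\ref{comp}) and $qT>a$, every summand has $v^0$-value at least $a-q\delta-v(b^\beta)$. Therefore $v^1(f)\ge a-q\delta+2\delta|\beta|\ge a-2\delta a/T$.
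\end{proof}

\subsection{Norms.}

Let $E$ be a $k$-vector space of dimension $l+1\le N+1$. A {\em tensor} over a $k$-algebra is an element of $\Sym^dE$ with $d\le K$, or of $\bigwedge^jE^*$ with $j\le l$, with coefficients in that algebra.

\begin{lem}\label{low}
Let $\phi$ be a tuple of tensors over a field $\kappa\supseteq k$ which is unstable for $\mathrm{SL}(E)$ over $\bar\kappa$. Then Kempf's optimal destabilizing filtration of $E\otimes\bar\kappa$ is defined over $\kappa$.
\end{lem}

\begin{proof}
The filtration is unique \cite{Ke}, so its field of definition $\kappa'$ is finite and purely inseparable over $\kappa$. Suppose $\kappa'\ne\kappa$, and let $\partial\ne0$ be a $\kappa$-derivation of $\kappa'$. It does not preserve the filtration. Hence, in an adapted basis, it acts on $E\otimes\kappa'$ as $\partial_0+\xi$, where $\partial_0$ differentiates the coefficients and the matrix $\xi$ has a lowest component $\xi_-$ of negative weight.

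Let $\phi_0$ be the lowest component of $\phi$. From $\partial\phi=0$ we get $\xi_-\phi_0=0$. As $p>NK$, the matrix $\exp\xi_-$ is defined and acts on tensors by the exponential series. So it fixes $\phi_0$. The filtration is also the optimal one for $\phi_0$ \cite{RR}, and is therefore preserved by $\exp\xi_-$. This is absurd.
\end{proof}

Let $L$ be a valued field over $k$. A {\em norm} $\nu$ on $E\otimes L$ is given by a basis $e_i$ of determinant $1$ and real weights $\lambda_i$, through $\nu(\sum a_ie_i)=\min(v(a_i)+\lambda_i)$. Its {\em total weight} is $\sum\lambda_i$. It induces norms on tensors. Any two norms can be given by the same basis.

\begin{lem}\label{inv}
Fix a rational total weight and finitely many conditions $\nu(\phi)\ge a_\phi$, where the $\phi$ are tensors over a $k$-algebra $A$ and $a_\phi\in\Q$. There are finitely many $P_i\in A$ and $a_i\in\Q$ such that, for every homomorphism from $A$ to a valued field $(L,v)$:
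\begin{enumerate}
\item if some norm on $E\otimes L$ satisfies the conditions, then $v(P_i)\ge a_i$ for all $i$;
\item if $v$ is discrete or trivial and $v(P_i)\ge a_i$ for all $i$, then some norm on $E\otimes L$ with rational weights satisfies the conditions.
\end{enumerate}
\end{lem}

\begin{proof}
After a shift we may assume that the total weight is $0$. The ring of $\mathrm{SL}(E)$-invariants of such tuples of tensors is finitely generated \cite{Ha}. Evaluate multihomogeneous generators at our tuple to get the $P_i$. For a generator of multidegree $(m_\phi)$, put $a_i=\sum m_\phi a_\phi$. Computing $P_i$ in a basis that defines $\nu$ gives (1).

For (2), let $\mu$ be the supremum over all norms of $\min_\phi(\nu(\phi)-a_\phi)$. For a fixed basis this is a linear program, so we are done if $\mu>0$. Suppose $\mu\le0$. The values of these linear programs lie in one discrete set. Hence $\mu$ is attained by a norm $\nu$ with rational weights. Let $\bar\phi$ be the initial form of $\phi$ in degree $a_\phi+\mu$. It is a tensor of the graded module $\gr_\nu(E\otimes L)$, and we view it over the fraction field $\kappa$ of $\gr L$.

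Suppose that the tuple $(\bar\phi)$ is unstable. By Lemma~\ref{low}, its optimal filtration is defined over $\kappa$. It is invariant under the action of $k^*$ that defines the grading, so it has a homogeneous adapted basis. Lift this basis and perturb the weights of $\nu$ in the direction of the filtration. This increases $\min_\phi(\nu(\phi)-a_\phi)$, which is impossible.

So some generator does not vanish at $(\bar\phi)$. For it, $v(P_i)=\sum m_\phi(a_\phi+\mu)$. Thus $\mu=0$.
\end{proof}

\subsection{Blocks.}

Let $R=A[[z]]$ with $A=k[[b]]$ and $z=(z_1,\dots,z_l)$. Let $\rho_1\ge\dots\ge\rho_l>0$ be rational, with $\rho_1\le2\rho_l$.

\begin{defn}
A valuation $v$ of $R$ has {\em shape $\rho$ over $A$} if the following holds. There are a map from $R$ to a valued field $L$ inducing $v$, and a basis $D_1,\dots,D_l$ of the lattice spanned by the $\partial/\partial z_i$ over the valuation ring of $L$, such that the Taylor expansions $g(z+\sum s_iD_i)=\sum g_\alpha s^\alpha$ satisfy
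\[ v(g_\alpha)+\langle\rho,\alpha\rangle\ge v(g)\qquad\text{for all $g\in R$ and all $\alpha$}.\footnote{Geometry: the fibre through the generic point of $v$ contains a polydisc with radii given by $\rho$, on which no function is larger than it is at $v$.}\]
\end{defn}

Since $\rho_1\le2\rho_l$, this does not depend on the choice of $z$ with $R=A[[z]]$. The matrix $(D_iz_j)$ is unimodular and $v(D_iz_j)\ge v(z_j)-\rho_i$. Hence $v(z_i)\le\rho_i$ once the $z_i$ are sorted by value. The {\em deficiency} $\delta_z$ is the minimum of $\sum(\rho_i-v(z_i))$ over all choices of $z$. We fix a sorted $z$ attaining it.

For the rest of this subsection, $v$ has shape $\rho$ and discrepancy at most $\sum\rho_i+\sum v(b_j)+\delta_b$. We put $\delta=\delta_z+\delta_b$. The block is charged with $l$ consecutive coefficients among $c_1,\dots,c_N$. We write $c(\rho)$ for its price and $c_*$ for the last of these coefficients. We assume that the block is narrow:
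\begin{equation}\label{narrow}
\rho_1-\rho_l+\delta\le c_*\rho_l/20N .
\end{equation}
Put $u_0=v(z_l)$ and $T=Ku_0$.

\paragraph{Frames.} Let $E$ have the basis $\iota,z_1,\dots,z_l$, where $\iota$ stands for the constant function. Polynomials in $z$ of degree at most $d$ are elements of $\Sym^dE$, and the $\partial/\partial z_i$ lie in $E^*$. Given a map from $A$ to a valued field $L$, a {\em frame} is a norm $\nu$ on $E\otimes L$ of total weight $\sum\rho_i$ that satisfies three groups of conditions.
\begin{enumerate}
\item $\nu(\iota)\ge0$ and $\nu(z_i)\ge v(z_i)$.
\item Every wedge product of $j$ of the $\partial/\partial z_i$ has norm at least $-(\rho_1+\dots+\rho_j)$.
\item Let $a=T$, or let $a<T$ be a value of $v$, and put $d=\lfloor a/u_0\rfloor$. Fix finitely many $g\in A[z]$ of degree at most $d$ which, together with $(z)^{d+1}$, generate the ideal $\{v\ge a\}$. For these, $\nu(g)\ge a$ in $\Sym^dE\otimes L$.
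\end{enumerate}
The shape of $v$ provides a frame over $(A,v)$. Namely, give weight $0$ to $\iota$, and weight $\rho_i$ to the affine functions that are dual to the $D_i$ and vanish at the point $z\in L^l$.

Any frame can be given by a basis $\iota,\ \ell_i-h_i\iota$, where the $\ell_i$ form a unimodular basis of linear forms. Call the weights $e$ and $r_1\ge\dots\ge r_l$. The first two conditions say that $e\ge0$, imply $r_i\ge v(z_i)$, and make
\[ \omega=\max_j\ \sum_{i\le j}(\rho_i-r_i) \]
a maximum of nonnegative numbers. We call $\omega$ the {\em saving} of the frame. We have $e=\sum(\rho_i-r_i)\le\omega\le\delta$ and $|r_i-\rho_i|\le\omega$.

Take the Gauss valuation over $L$ in which $\ell_i-h_i$ has value $r_i-e$, and divide it by $1-e/u_0$. Call the result $v_\nu$. Its weights are
\[ \rho'_i=\frac{r_i-e}{1-e/u_0}=r_i+e\,\frac{r_i-u_0}{u_0-e}.\]
Summation by parts gives $c(r)\le c(\rho)-c_*\omega$. With (\ref{narrow}) we get
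\begin{equation}\label{save}
c(\rho')\le c(\rho)-c_*\omega/2,\qquad |\rho_i'-\rho_i|\le2\delta .
\end{equation}
A polynomial $g$ from the third condition has Gauss value at least $a-ed\ge a(1-e/u_0)$. Likewise $v_\nu(z_i)\ge u_0$. Hence $v_\nu$ is defined on $R$, and
\begin{equation}\label{trunc}
v_\nu(g)\ge\min(v(g),T)\qquad\text{for all }g\in R .
\end{equation}

If the defect of $v$ lies mostly in the block, then there is a real saving.

\begin{lem}[Saving]\label{gain}
Suppose $\delta_b\le\delta_z/2N$. Put $\mu=(1-2\delta/T)^{-1}$. Then $v$ is dominated by a monomial valuation in variables $(\ell,b)$, with weights $\mu(v(b_j)+2\delta)$ on $b$ and weights $\rho''$ on $\ell$, where
\[ |\rho''_i-\rho_i|\le C\delta,\qquad c(\rho'')\le c(\rho)-c_*\delta/C .\]
\end{lem}

\begin{proof}
In this proof, frames are taken along the map $b\mapsto0$, over arbitrary valued fields. The zero valuation on $k$ pulls back to a valuation of $A$ that dominates $v$. So frames over $k$ exist, by Lemma~\ref{inv}. Let $\omega^*$ be the supremum of the savings of all frames. A saving can be imposed by strengthening the second condition. By Lemma~\ref{inv} with $A=k$, there is thus a frame $\nu_0$ over $k$ with saving at least $\omega^*/2$. Its $h_i$ vanish, since $e<u_0$. Let $\ell_i$ be its linear forms.

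{\em Step 1: every frame $\nu_1$ satisfies $\nu_1\ge\nu_0-4\omega^*$ on $E$.} Give both norms by one basis, and interpolate the weights linearly. This gives frames $\nu_s$ for $0\le s\le1$. Let $\xi_0,\dots,\xi_l$ be the slopes of the weights. Their sum is $0$.

The function $\Sigma_j(s)=r_1(s)+\dots+r_j(s)$ is minus the least norm of a wedge product of $j$ of the $\partial/\partial z_i$. It is convex and varies by at most $\omega^*$. So its right derivative at $1/2$ has absolute value at most $2\omega^*$. For $s$ slightly larger than $1/2$, the least norms are attained by one generic flag of constant vector fields. Gaussian elimination gives this flag a basis with distinct leading terms. Hence the derivatives are the partial sums of some ordering of the $\xi_i$. Therefore $|\xi_i|\le4\omega^*$.

{\em Step 2: $\delta_z\le C\omega^*$.} Regard the conditions for a frame as conditions over $R$. Add the condition $\nu(\mathrm{ev})\ge0$, where $\mathrm{ev}\in E^*\otimes R$ sends $\iota$ to $1$ and $z_i$ to $z_i$. The frame provided by the shape of $v$ satisfies it. Lemma~\ref{inv} gives $P_i\in R$ with $v(P_i)\ge a_i$.

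Let $u$ be any discrete valuation of $k[[z]]$ with $u(P_i(z,0))\ge a_i$. By the same lemma it carries a frame $\nu_1$ with $\nu_1(\mathrm{ev})\ge0$. By Step 1,
\[ u(\ell_i)\ge\nu_1(\ell_i)\ge\rho_i-5\omega^* .\]
Let $\omega_1$ be rational and slightly larger than $\omega^*$. By the valuative criterion, $\ell_i$ placed in degree $\rho_i-5\omega_1$ is integral over the Rees algebra generated by the $P_i(z,0)$ in the degrees $a_i$. The $\ell_i$ thus generate a finite module over this algebra. So for every $\alpha$ there is $f\in R$ with
\[ f(z,0)=\ell^\alpha,\qquad v(f)\ge\sum_i\alpha_i(\rho_i-5\omega_1)-\mathrm{const},\]
where the constant does not depend on $\alpha$.

Take $\ell^\alpha=\ell_i^q\prod_j\ell_j^{q-1}$. Put $z'_i=\Tr_q(f\prod_jb_j^{q-1})$, computed in the variables $(\ell,b)$. Then $z_i'(z,0)=\ell_i$. The bound on the discrepancy gives
\[ v(z'_i)\ge\rho_i-5(l+1)\omega_1-\delta_b-O(1/q).\]
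Since $R=A[[z']]$, we get $\delta_z\le5l(l+1)\omega^*+l\delta_b$. The claim follows from $l\delta_b\le\delta_z/2$.

{\em Step 3.} By (\ref{trunc}), Lemma~\ref{roots} applies with $v^0=v_{\nu_0}$. So $\mu v^1$ dominates $v$, and $\rho''=\mu\rho'$. The factor $\mu$ changes these weights by at most $C\delta/K$. The estimate now follows from (\ref{save}), Step 2 and $K\ge C_2/c_N$.
\end{proof}

An improvement on the base lifts to the block at almost no charge. This is our descent in dimension.

\begin{lem}[Lifting]\label{lift}
Let $u$ be a monomial valuation of $A$ that dominates $v|_A$. There are $e\in[0,\delta]$ and a valuation $v^\sharp$ dominating $v$ with these properties.
\begin{enumerate}
\item $v^\sharp|_A=\mu u$, where $1\le\mu\le1+C(e+\delta/K)/\rho_l$.
\item $v^\sharp$ has a shape $\rho''$ with $|\rho''_i-\rho_i|\le C\delta$ and $c(\rho'')\le c(\rho)-c_*e/2+C\delta/K$.
\item Its deficiency is at most $C\delta$. Its discrepancy is at most $\sum\rho''_i$ plus the sum of the weights of $\mu u$.
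\end{enumerate}
\end{lem}

\begin{proof}
There is a frame over an extension of $(A,v)$. Lemma~\ref{inv} gives $u(P_i)\ge v(P_i)\ge a_i$, and hence a frame $\nu$ over the fraction field of $(A,u)$. Apply Lemma~\ref{roots} to all the variables of $R$, with $v^0=v_\nu$ and no Gauss variables. It shows that $v^\sharp=v_\nu/(1-2\delta/T)$ dominates $v$. Then (1) and (2) follow from the definition of $v_\nu$ and from (\ref{save}).

The deficiency is bounded because $v^\sharp(z_i)\ge v(z_i)$. For the discrepancy, use the $p$-basis formed by the $\ell_i-h_i$ and the variables in which $u$ is monomial. Its Jacobian has value $0$, and $v^\sharp$ is a Gauss valuation in it.\footnote{It matters that the $h_i$ and $\ell_i$ are defined over the fraction field of $A$ itself. This rests on Lemma~\ref{low}, which is the only place where we use that $p$ is large.}
\end{proof}

\subsection{Tiers.}

Let $R=k[[x_1,\dots,x_n,t,\sigma]]$, where $\sigma$ may be absent. We call $t$ and $\sigma$ the {\em parameters}. The variable $\sigma$ is free of charge. Let $w_1\ge\dots\ge w_n$, and cut $\{1,\dots,m\}$ into consecutive blocks, for some $m\le n$.

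\begin{defn}
A valuation $v$ of $R$ is {\em tiered}, with weights $w$ and scale $\Delta$, if the following holds.
\begin{enumerate}
\item On the {\em bottom ring} $k[[x_{m+1},\dots,x_n,t,\sigma]]$ it is monomial, with weights $w_i$ on the $x_i$.
\item For each block, let $A$ be the power series ring in all later variables and the parameters, and let $R'$ be obtained by adjoining the block. Then $v|_{R'}$ has shape $(w_i)_{i\in\text{block}}$ over $A$. Its discrepancy is at most the sum of the weights of the variables of $R'$, a parameter having its value as weight.
\item The sum $\delta(v)$ of the deficiencies of the blocks is at most $\Delta$, and $\Delta\le\varepsilon_mw_m$. For $i\le m$, the difference $w_i-w_{i+1}$ exceeds $\Gamma\Delta$ exactly when $i$ ends a block.\footnote{There is no condition on the difference for $i=n$.}
\end{enumerate}
\end{defn}

\begin{prop}\label{tier}
A tiered valuation $v$ is dominated by a monomial valuation which has the parameters among its variables and whose price is at most
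\[ c(w,v(t))-c_m\,\delta(v)/C .\]
\end{prop}

\begin{proof}
We first ignore the price of the boundary. Let $R'$ contain the last $h$ blocks, and let $\delta$ be the sum of their deficiencies. We show by induction on $h$ that $v|_{R'}$ is dominated by a monomial valuation as follows: its coordinate weights are within $C^h\delta$ of the $w_i$, and their price, with the original indices, is lower by at least $c_m\delta/C^h$. As $\Gamma$ is large, such displacements do not mix different blocks. As $C_0$ is large, (\ref{narrow}) holds for all valuations that occur. The case $h=0$ is trivial.

Write $R'=A[[z]]$. Choose the variables $b$ of $A$ so as to attain the deficiency of each of its blocks. Let $\delta_b$ be the sum of these deficiencies, and let $c_{**}\le c_*/C_1$ be the coefficient following $c_*$.

If $\delta_b\le\delta_z/2N$, apply Lemma~\ref{gain}. The coordinate weights of $A$ rise by at most $C\delta$. This costs $Cc_{**}\delta$, which is small compared with the saving $c_*\delta/C$.

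Otherwise $\delta\le(2N+1)\delta_b$. By induction, $v|_A$ is dominated by a monomial valuation $u$ that saves $c_m\delta_b/C^{h-1}$. Apply Lemma~\ref{lift}. The factor $\mu$ raises the price of $A$ by at most $Cc_{**}(e+\delta/K)$, and the term in $e$ is paid by $c_*e/2$. The net charge is thus at most $C\delta/K$. For $v^\sharp$ we have $\delta_b=0$. So the previous case applies to $v^\sharp$, and dominates it by a monomial valuation at no further charge. Since $K\ge C_2/c_N$, the saving on $A$ prevails. This completes the induction.

Let $v'$ be the resulting valuation of $R$. Apply Lemma~\ref{roots} to $v$, in variables attaining $\delta(v)$, with $b=t$, with $v^0=v'|_{t=0}$ and with $T\to\infty$. This resets the weight of each $t_j$ to $v(t_j)+2\delta(v)$, at a charge of at most $4c_{N+1}\delta(v)$.
\end{proof}

%-------------------------------------------------
\section{Bargains}

We now compare the centers in a family with the centers at a special member. Tiered valuations arise in two situations.
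\begin{itemize}
\item[(I)] $V=k((\sigma))$ is trivially valued, and $R=k[[x,t,\sigma]]$.
\item[(II)] $V=k[[\sigma]]$ with $v(\sigma)>0$, and $R=k[[x,t]]$.
\end{itemize}
In both, $v$ is the restriction to $R$ of a valuation of $S=V[[x,t]]$ which is monomial over $V$ in variables $(y,t)$, with weights $w_1\ge\dots\ge w_n$ on $y$. Sort $x$ by value. Then $v(x_i)\le w_i$, because the linear parts of the $x_i$ are independent.

\begin{lem}\label{type}
Suppose $\sum(w_i-v(x_i))\le\Delta\le\varepsilon_mw_m$, and let the blocks be cut at the gaps larger than $\Gamma\Delta$, one of which follows $w_m$ if $m<n$. If $j$ begins a block or $j=m+1$, then $v$ is monomial on $S_j=V[[x_j,\dots,x_n,t]]$ in suitable variables, with weights $w_j,\dots,w_n$. Moreover, conditions {\rm(2)} and {\rm(3)} for a tiered valuation hold.
\end{lem}

\begin{proof}
For $i<j$ we have $v(x_i)>w_j$. So the linear part of $x_i$ in $y$ involves only $y_1,\dots,y_{j-1}$. Hence $(y_1,\dots,y_{j-1},x_j,\dots,x_n,t)$ is a system of variables of $S$ over $V$. For $i\ge j$, replace $y_i$ by the element of $S_j$ to which it is congruent modulo $(y_1,\dots,y_{j-1})$. By Lemma~\ref{recog} this does not change $v$. Doing this for all blocks proves the first assertion.

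Let $z$ be the block of $x$ beginning with $j$. Choose the $D_i$ dual to the differentials of the $y_i$ of this block. Translation by $\sum s_iD_i$ fixes the later variables. It sends $y_i$ to $y_i+s_i$ plus terms of order at least $2$ in $s$. Since the weights in a block differ by a factor at most $2$, this gives the shape.

In case (I), the discrepancy can be computed in the $p$-basis $(y,t,\sigma)$ of $S_j$. In case (II), do the same and apply the result to $\sigma^{q-1}f$. The contribution of $\sigma$ then cancels. Condition (3) is clear.
\end{proof}

\begin{prop}[Specialization]\label{spec}
Let $I\subseteq k[[x,t,\sigma]]$, and let $F$ be a center of $k((\sigma))[[x,t]]$ that is admissible for $I$. Then one of the following holds.
\begin{enumerate}
\item $F$ {\em extends}: it is defined by coordinates $y$ such that $(y,t,\sigma)$ is a regular system of parameters of $k[[x,t,\sigma]]$.
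\item The ideal $I|_{\sigma=0}$ has an admissible center of price less than $c(F)$.
\end{enumerate}
In both cases $\gamma(I|_{\sigma=0})\le c(F)$.
\end{prop}

\begin{proof}
Fix coordinates for $F$, with sorted weights $w$. For $\theta>0$, let $v_\theta$ be obtained by raising the coordinate weights to $w_i^\theta=\max(w_i,\theta)$ and the boundary weights to at least $2\theta$. Let $\delta(\theta)$ be the minimum of $\sum(w_i^\theta-v_\theta(x_i))$ over all systems $(x,t,\sigma)$ of $R=k[[x,t,\sigma]]$ in which $x$ vanishes on the $\sigma$-axis.

For $\theta$ bounded away from $0$, only monomials of bounded degree matter. So $\delta$ is continuous and piecewise linear with rational data. It vanishes for $\theta\ge w_1$. Let $m(\theta)$ be the number of $w_i>\theta$, and let $\Theta$ be the set of $\theta<w_1$ with $\delta(\theta)>\varepsilon_{m(\theta)}\theta$.

{\em Suppose $\Theta\neq\emptyset$.} Let $\theta=\sup\Theta$, and let $m'$ be the number of $w_i\ge\theta$. Then
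\[ \varepsilon_{m'}\theta\le\delta(\theta)\le\varepsilon_{m(\theta)}\theta .\]
Take $x$ attaining $\Delta=\delta(\theta)$, and cut the weights $w^\theta$ at the gaps larger than $\Gamma\Delta$. If one of the pieces contains the weight $\theta$, put it into the bottom ring. The other pieces are the blocks, so $m\le m(\theta)$.

The coordinate weights in the bottom ring lie in $[\theta,2\theta]$. Quadratic terms and boundary terms have value at least $2\theta$. So on this ring the valuation depends only on a flag of linear forms over $k((\sigma))$, and such a flag has an adapted basis over $k[[\sigma]]$. After a linear change of the bottom variables, Lemma~\ref{type} shows that $v_\theta$ is tiered. By minimality, $\delta(v_\theta)=\delta(\theta)$.

Proposition~\ref{tier} saves at least $c_{m'}\varepsilon_{m'}\theta/C$. Raising the weights has cost at most $4c_{m'+1}\theta$, which is less because $C_1$ is large. Setting $\sigma=0$ in the resulting center gives (2).

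{\em Suppose $\Theta=\emptyset$.} Let $\theta$ be small, and take $x$ attaining $\delta(\theta)$. Then $v_\theta(x_i)\ge w_i-\theta$. Consider a monomial of $x_i$, in the variables defining $F$, whose weight for $F$ is less than $w_i$. Since $\theta$ is small, it involves a variable of weight $0$. Hence $v_{2\theta}(x_i)\ge w_i$.

For $w_i>0$, the ideals $\{v_{2\theta}\ge w_i\}$ of $R$ decrease to $F^{w_i}\cap R$ as $\theta\to0$. By Chevalley's lemma they eventually lie in $(F^{w_i}\cap R)+\mm^2$. So we may take $x_i\in F^{w_i}$, and Lemma~\ref{recog} gives (1).
\end{proof}

\begin{prop}[Rigidity]\label{rigid}
Let $F$ be an optimal center for $I\subseteq k[[x,t]]$, defined by $x$. Let $y\in k[[x,t,\sigma]]^n$ with $y|_{\sigma=0}=x$. Let $F'$ be the center defined by $(y,t)$ with the weights of $F$, and with weight $0$ for $\sigma$. If $I\subseteq F'^1$, then $F'$ is the extension of $F$.
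\end{prop}

\begin{proof}
Give $\sigma$ the weight $\lambda>0$ instead, and restrict the resulting valuation to $R=k[[x,t]]$. Call it $v_\lambda$. Setting $\sigma=0$ shows that the valuation $v_F$ of $F$ dominates $v_\lambda$. The number $\Delta=\sum(w_i-v_\lambda(x_i))$ is continuous in $\lambda$ and vanishes for large $\lambda$. If it always vanishes, we are done by Lemma~\ref{recog}.

Otherwise choose $\lambda$ so that $\Delta>0$ is very small. Take as blocks the sets of coordinates of equal positive weight. By Lemma~\ref{type}, $v_\lambda$ is tiered. If $\delta(v_\lambda)=0$, there are coordinates $x'$ with $v_\lambda(x'_i)\ge w_i$. They define $F$ by Lemma~\ref{recog}. Then $v_\lambda\ge v_F$, contrary to $\Delta>0$. So $\delta(v_\lambda)>0$, and Proposition~\ref{tier} gives an admissible center cheaper than $F$. This is a contradiction.
\end{proof}

\begin{prop}\label{unique}
Let $F$ be an optimal center for a proper ideal $I\subseteq k[[x,t]]$, and let $J$ be the initial ideal.
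\begin{enumerate}
\item $F$ is the only optimal center for $I$.
\item It remains optimal when coordinates are added to the ring, up to dimension $N$.
\item Let $q$ be a $k$-point of $\Spec\gr_FR$ over the closed point, other than the vertex. Then $\gamma(J,q)>\gamma(I)$, where the boundary at $q$ consists of the $t_j$ vanishing there.
\end{enumerate}
\end{prop}

\begin{proof}
Let $M$ be a common denominator of the weights. Let $\sigma\cdot(x,t)$ denote the action of the multiplicative group with weights $M(w,w')$. We view $J$ as a homogeneous ideal of $k[[x,t]]$.

We first show that $F$ is the only optimal center for $J$. Let $G$ be one. Proposition~\ref{rigid}, applied to the translates of $G$ by $1+\sigma$, shows that the ideals $G^a$ are homogeneous. So $G$ has homogeneous coordinates, and these also define $F$. In these coordinates, move the weights of $F$ a little towards those of $G$. The center stays admissible for $I$, because the monomials of $I$ of $F$-weight exactly $1$ come from $J$. By convexity the price does not rise, so it is constant along this segment. At the rational points of the segment the sorted weights are then constant. Hence the segment is a point and $G=F$.

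(1) Let $F'$ be optimal for $I$. The ideal generated by the $\sigma^{-M}f(\sigma\cdot(x,t))$, for $f\in I$, specializes to $J$. The translate $F'_\sigma$ of $F'$ is admissible for it. Since $\gamma(J)=c(F')$, Proposition~\ref{spec} shows that $F'_\sigma$ extends. Its special fibre is optimal for $J$, so it is $F$. Thus $F'$ has the weights of $F$, and there are $Y_i\in(F'_\sigma)^{w_i}\cap k[[x,t,\sigma]]$ with $Y_i|_{\sigma=0}=x_i$.

These intersections are homogeneous when $\sigma$ has degree $-1$. So we may take $Y_i$ homogeneous of degree $Mw_i$. Then $Y_i=\sigma^{-Mw_i}y_i(\sigma\cdot(x,t))$, where the $y_i$ are coordinates with $y_i\in F^{w_i}\cap F'^{w_i}$. By Lemma~\ref{recog}, $F'=F$.

(2) Add one coordinate $\sigma$, and let $F'$ be optimal in the larger ring. Then $c(F')\le c(F)$. Apply Lemma~\ref{adapt} with $t_0=\sigma$ and set $\sigma=0$. It follows that $\sigma$ is a coordinate of weight $0$ for $F'$, and that $F'|_{\sigma=0}=F$. Now use Proposition~\ref{rigid}.

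(3) Suppose $\gamma(J,q)\le\gamma(I)$. Let $t'$ be the boundary at $q$, and write $\gamma'$ for optimal prices at the vertex with respect to $t'$. Translate the optimal center at $q$ along the orbit $\sigma\cdot q$, which tends to the vertex. Lemma~\ref{adapt} and Proposition~\ref{spec} give
\[ \gamma(I)=\gamma(J)\le\gamma'(J)\le\gamma(J,q),\]
so equality holds throughout. Therefore the family extends, and its special fibre $G$ is optimal for the boundary $t'$. By Lemma~\ref{adapt}, $G$ is also a center for the boundary $t$, of the same price. Hence $G=F$. By Proposition~\ref{rigid} the family is constant. So the orbit lies in the support of $F$, which is false.
\end{proof}

\paragraph{Global centers.} A {\em center} on a regular scheme with a strict normal crossings divisor is a filtration by ideal sheaves which at each point is either trivial or a center in the local sense. If $M$ is a common denominator of its weights, put
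\[ \mathcal R=\bigoplus_{j\in\Z}F^{j/M}\tau^{-j}.\]
The {\em weighted blowup} $B^+$ is the complement in $\Spec\mathcal R$ of the zero set of the terms with $j>0$. It is regular, because $\mathcal R/\tau=\gr_F$ and $\mathcal R[1/\tau]=\OO[\tau^{\pm1}]$ are. Its boundary consists of $\tau$ and the $t_j\tau^{-Mw'_j}$, and again has strict normal crossings. The {\em transform} of an ideal $I\subseteq F^1$ is $I'=\tau^{-M}I\,\OO_{B^+}$.

Setting $\tau=0$ turns $I'$ into the initial ideal, and turns admissible centers into admissible centers of no larger price. So if $F$ is optimal at a closed point $o$, Proposition~\ref{unique} gives
\begin{equation}\label{up}
\gamma(I',q)>\gamma(I,o)\qquad\text{at all closed points $q$ of $B^+$ over $o$.}
\end{equation}

\begin{thm}\label{center}
Let $W$ be a smooth $k$-variety of dimension at most $N$ with a strict normal crossings divisor, and let $I$ be an ideal sheaf. Then $\gamma$ is lower semicontinuous on the closed points. If $\dim W<N$ and $I\ne\OO_W$, there is a unique center on $W$ whose support is the locus where $\gamma$ is minimal and which is optimal at every closed point of this locus.
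\end{thm}

\begin{proof}
Let $o$ be a closed point of $V(I)$. By Lemma~\ref{exist}, there is an $M$ such that no value of $\gamma$ lies in $[\gamma(o)-2/M,\gamma(o))$. A point with $\gamma<\gamma(o)$ therefore has an admissible center of price less than $\gamma(o)$ with all weights in $\{1/M,2/M,\dots,1\}$. Such centers depend only on $M$-jets of coordinates. So they are parametrized by finitely many varieties over the strata of the boundary.

Suppose $o$ lies in the closure of their images. Then we get an arc through $o$ with such a center at its generic point. Proposition~\ref{spec}, followed by Lemma~\ref{adapt} for the boundary components that the arc leaves, gives $\gamma(o)<\gamma(o)$. This proves semicontinuity. In particular $\gamma$ has a minimum $\gamma_0$.

Let $\gamma(o)=\gamma_0$. By Lemma~\ref{exist}, the optimal center at $o$ spreads to an admissible center $F$ on an \'etale neighborhood $U$. Along its support it has price $\gamma_0$, so it is optimal there. The closed set $\{\gamma\le\gamma_0\}$ of $B^+$ is invariant under the multiplicative group. By (\ref{up}) it misses the fibre over $o$. The quotient of $B^+$ is proper over $U$, so after shrinking $U$ this set is empty. Off the support, $B^+\to U$ is a trivial torus bundle. Hence $\gamma>\gamma_0$ there, by Proposition~\ref{unique}(2). By uniqueness, these local centers descend and glue.
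\end{proof}

%-------------------------------------------------
\section{Transcription}

Let now $\oo$ be a discrete valuation ring of characteristic zero, with uniformizer $\pi$ and perfect residue field of characteristic $p$. An ideal is {\em vertical} if it contains a power of $\pi$. Iterated weighted blowups are recorded in the following variant of the habitats of \cite{HS}.

\begin{defn}
A {\em graded habitat} of dimension $n$ consists of an integral flat projective $\oo$-scheme $Y$ of dimension $n$, a lattice $\Lambda$, a finitely generated $\Lambda$-graded $\OO_Y$-algebra $\cA$ with $\cA_0=\OO_Y$, and a divisor $E$ on $B=\Spec\cA$, such that:
\begin{enumerate}
\item $B$ is regular and integral;
\item $E$ lies in the special fibre, has strict normal crossings, and its components have homogeneous ideals;
\item for $y\in Y$, the degrees of the homogeneous units of $\cA_y$ form a subgroup $\Lambda_y$ of finite index, and $\Lambda_y=\Lambda$ on the generic fibre.
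\end{enumerate}
\end{defn}

The split torus $\TT$ with character lattice $\Lambda$ acts on $B$ with quotient $Y$. The weighted blowup of a homogeneous center with vertical support is again a graded habitat, with lattice $\Lambda\oplus\Z$. Its quotient is $\Proj\bigoplus_{j\ge0}(F^{j/M})_0$, which is the blowup of $Y$ along a vertical ideal.

\paragraph{Charts.} The ring $\cA_y$ has a unique maximal homogeneous ideal, and the residue ring is a graded field with degrees $\Lambda_y$. This ideal is generated by a homogeneous regular system of at most $n$ parameters, which may be chosen to include the boundary. Every element of $\Lambda$ is the degree of a nonzero section of $\cA_y$. So the degrees of the parameters generate $\Lambda/\Lambda_y$.

Hence there is a direct summand $\Lambda'$ of rank at most $n$ with $\Lambda'+\Lambda_y=\Lambda$. For any direct summand with this last property, $B$ is near $y$ the product of a torus with $\Spec\bigoplus_{\chi\in\Lambda'}\cA_\chi$. All homogeneous ideals come from the second factor. We call this factor a {\em chart} if $\Lambda'$ has rank at most $n+1$. Charts have dimension at most $2n+1$. Any two of them receive smooth maps from a common factor of dimension at most $3n+2$. We therefore take $N=3n+2$, and assume $p>NK$.

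\begin{thm}\label{princ}
Let $I$ be a homogeneous vertical ideal on a graded habitat of dimension $n$. There is a finite sequence of weighted blowups of homogeneous vertical centers after which $I$ is locally generated by a monomial in the boundary.

Suppose that a smooth group scheme $G$ over $\oo$ acts on $B$, commutes with $\TT$, and preserves $I$ and each boundary component. Then the action lifts to these blowups and preserves each boundary component.
\end{thm}

\begin{proof}
{\em Suppose first that $\pi\in I$.} We construct the center over the strict henselization of $\oo$, whose residue field is an algebraically closed field $k$. Being unique, the center will descend to $\oo$.

Let $W$ be a chart. The subscheme $Z=V(I)\subset W$ is a $k$-scheme. A regular system of parameters $(x,t)$ at a closed point of $Z$ defines an unramified map from a neighborhood in $Z$ to affine space over $k$. Locally this map factors through a closed embedding of $Z$ into a $k$-variety $W^\flat$ that is \'etale over affine space. Thus $\dim W^\flat=\dim W$, and $t$ defines a boundary on $W^\flat$.

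By Lemma~\ref{recog}(b), at all nearby closed points of $Z$ the schemes $W$ and $W^\flat$ have the same admissible centers with weights at most $1$, and the same initial ideals. So Proposition~\ref{unique} and Theorem~\ref{center} hold for $(W,I)$. Here a center passes from $W^\flat$ to $W$ through the ideals $F^a\OO_Z$ with $a\le1$. By Proposition~\ref{unique}(2), neither $\gamma$ nor the optimal centers depend on the chart. We obtain a center $F$ on $B$, supported where $\gamma$ is minimal.

This center is invariant under the points of $\TT$ and $G$ with values in the strict henselization. These groups are smooth, and the $V(F^a)$ with $a\le1$ lie in the special fibre. So $F$ is invariant under $\TT$ and $G$.

Blow up $F$. The transform $I'$ again contains $\pi$. The weighted blowup of a chart with $\Lambda'$ of rank at most $n$ is a chart of the new habitat. Over the support of $F$, inequality (\ref{up}) holds, since its proof uses only the initial ideal. Elsewhere $\gamma$ is unchanged. Hence the minimum of $\gamma$ increases strictly. By Lemma~\ref{exist}, the transform becomes the unit ideal after finitely many steps. Boundary equations pull back to monomials in the boundary. So $I$ has become such a monomial.

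{\em Now suppose $\pi^j\in I$.} By the first case we can make $I+(\pi)$ a monomial ideal $(\mu)$. Then $I=\mu I_1$, where $I_1$ is homogeneous and $G$-invariant. It contains $\pi^j/\mu$, and hence $\pi^{j-1}$, because $\mu$ divides $\pi$. We conclude by induction on $j$.
\end{proof}

%-------------------------------------------------
\section{Endgame}

It remains to turn principalization into resolution, and to remove the stabilizers. For the first task we use a group of automorphisms congruent to the identity.

\begin{lem}\label{strict}
Let $X_0\subset\PP=\PP^{n-1}_\oo$ be integral and flat, of codimension $r\ge1$, with smooth generic fibre. Let $\mathfrak a$ be a vertical ideal on $\PP$. There is a sequence of weighted blowups of $\PP$ in vertical centers such that $\mathfrak a$ and $(\pi)$ become monomials in the boundary, and the strict transform $X'\subset B$ of $X_0$ is regular and meets the boundary transversally.
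\end{lem}

\begin{proof}
Let $I$ be the ideal of $X_0$. For a column $f$ of $r$ local sections of $I$ and local vector fields $\partial_i$ on $\PP$ over $\oo$, consider
\[ \det(\partial_1f,\dots,\partial_rf)\qquad\text{and}\qquad\det(f,\partial_2f,\dots,\partial_rf).\]
Let $\mathfrak j$ and $\mathfrak i$ be the ideals generated by the determinants of the first and second kind. Choose $s$ with $\pi^{s-1}\in\mathfrak j+I$ and $\pi^s\in\mathfrak a$. Put
\[ \mathfrak b=(\pi^{s(r+1)})+\sum_{j\ge0}\pi^{sj}\,\mathrm{Diff}^{\,j}\big(\pi^{sr}\mathfrak j+\pi^{s(r-1)}\mathfrak i\big),\]
where $\mathrm{Diff}^{\,j}$ denotes the differential operators of order at most $j$. We have $\mathfrak i\subseteq I$ and $\mathrm{Diff}^1\mathfrak i\subseteq\mathfrak j+I$. Therefore
\[ \mathfrak b\,\OO_{X_0}=\pi^{sr}\mathfrak j\,\OO_{X_0}.\]

Let $G$ be the smooth group scheme of invertible matrices $1+\pi^s(\ast)$, acting on $\PP$. It preserves $\mathfrak a$, and by Taylor's formula it preserves $\mathfrak b$. Apply Theorem~\ref{princ} to $\pi\mathfrak a\mathfrak b$. Each of the three factors becomes a monomial. The Lie algebra of $G$ generates the vector fields $\pi^s\partial$. These therefore lift to derivations of $\OO_B$ that preserve each boundary component.

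Let $q$ be a closed point of the special fibre of $X'$. Some $\pi^{sr}\det(\partial_1f,\dots,\partial_rf)$ generates the invertible ideal $\mathfrak b\,\OO_{X',q}$. It then also generates $\mathfrak b\,\OO_{B,q}$. By Cramer's rule and $\pi^{s(r-1)}\mathfrak i\subseteq\mathfrak b$, the entries $g_1,\dots,g_r$ of
\[ g=\pi^{-s}(\partial_1f,\dots,\partial_rf)^{-1}f \]
are regular at $q$. They vanish on $X'$. Moreover $\pi^s\partial_i(g_j)$ restricts on $X'$ to $1$ for $i=j$ and to $0$ otherwise.

Hence the $g_j$ and the boundary equations together are part of a regular system of parameters. The regular subscheme $V(g)$ contains $X'$, and both have codimension $r$. So they agree near $q$.
\end{proof}

\begin{lem}\label{destack}
Let $(Y,\cA,E)$ be a graded habitat on which $\pi$ is a monomial in the boundary. Then some blowup of $Y$ along a vertical ideal is regular, with special fibre supported on a strict normal crossings divisor.
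\end{lem}

\begin{proof}
If all $\Lambda_y$ equal $\Lambda$, then $B\to Y$ is a torus bundle, and $Y$ itself has these properties. Otherwise, among the finitely many $\Lambda_y$, choose one of largest index. Choose a nonzero homomorphism $\psi:\Lambda\to\Q/\Z$ that vanishes on it.

At each $y$ with $\psi(\Lambda_y)=0$, take a homogeneous regular system of parameters $x_i$ that includes the boundary. Let $\chi_i$ be their degrees. Give $x_i$ the weight $w_i\in[0,1)$ that represents $\psi(\chi_i)$. The value of a homogeneous element of degree $\chi$ is then congruent to $\psi(\chi)$ modulo $\Z$. By Lemma~\ref{recog}(a), the center does not depend on the parameters. So we obtain a homogeneous center $F$ on $B$. Its support is the fixed locus of the finite subgroup of $\TT$ defined by $\psi$, and is vertical. Put
\[ \Lambda^+=\{(\chi,a)\in\Lambda\times\Q:\ a\equiv\psi(\chi)\bmod\Z\},\qquad\mathcal R=\bigoplus_{(\chi,a)\in\Lambda^+}(F^a)_\chi\,\tau^{-a}.\]
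By the congruence above, $\mathcal R/\tau=\gr_F\cA$. Also $\mathcal R[1/\tau]\cong\cA[\tau^{\pm1}]$. So $\mathcal R$ is regular. Removing the zero set of the terms with $a>0$ gives a graded habitat over a vertical blowup of $Y$. Its boundary consists of $\tau$ and the transforms of the old boundary, and $\pi$ is still a monomial in it.

Off the support, the lattices of units are replaced by their preimages in $\Lambda^+$. At a point over $y$ in the support, some $x_i\tau^{-w_i}$ with $w_i>0$ is a unit. The new lattice of units then contains $\Lambda_y\times0$ and $(\chi_i,w_i)$. Its index is thus at most $w_i[\Lambda:\Lambda_y]<[\Lambda:\Lambda_y]$. Hence the number of lattices of the largest index has dropped. We conclude by induction on this index and this number.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $n=2d+2$, $N=3n+2$ and $p(d)=NK$. By Hironaka's theorem \cite{Hi}, the generic fibre of $X$ has a projective resolution that is an isomorphism over its smooth locus. Embed this resolution in $\PP^{2d+1}$ by a generic projection, and let $X_0\subset\PP^{2d+1}_\oo$ be its closure. Away from finitely many primes of $\oo$, the scheme $X_0$ is smooth over $\oo$ and the birational map $X_0\dashrightarrow X$ is a morphism.

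Localize at one of the remaining primes. The graph of the birational map is dominated by the blowup of $X_0$ along a vertical ideal \cite{RG}. Lift this ideal to a vertical ideal $\mathfrak a$ on $\PP^{2d+1}_\oo$, and apply Lemma~\ref{strict}. The scheme $X'$, with the restricted boundary, is a graded habitat. Its quotient $X_1$ is a vertical blowup of $X_0$. Since $\mathfrak a$ is invertible on $X'$, there is a torus invariant morphism $X'\to X$, and it factors through $X_1$. Lemma~\ref{destack} now gives a vertical blowup of $X_1$ which is regular and has a strict normal crossings special fibre.

For each of the finitely many primes, the composite is the blowup of a single vertical ideal on $X_0$ \cite{RG}. These ideals have disjoint supports. Let $Y$ be the blowup of their product. It is projective over $\oo$, maps birationally to $X$, and has properties (1) and (2). Its generic fibre is the chosen resolution, which gives (3).
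\end{proof}

\end{document}
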